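\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\covol}{covol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\title{Crystallization of Fekete points in several real variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fekete points of degree $n$ maximize the Vandermonde determinant over a compact set $K\subset\R^d$. We study them at the scale $1/n$ of their spacing. Near an interior point $x$, their structure is governed by a convex body $\Sigma(x)$, the dual unit ball of the Baran norm. We prove that they crystallize to a lattice if $\Sigma(x)$ is a parallelohedron whose belts have six facets, and that a periodic limit is possible only if $\Sigma(x)$ tiles space with some multiplicity. In particular, asymptotically all Fekete points of the deltoid, and of its analogue in every dimension, have a lattice environment. Those of a regular hexagon crystallize throughout the inscribed disc. Those of a ball or a simplex of dimension at least two have no periodic limit at any interior point.
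\end{abstract}

\section{Introduction and statement of results}

\subsection{Introduction}

Let $K\subset\R^d$ be compact with non-empty interior. Let $\Pi_n$ be the space of polynomials of total degree at most $n$, with dimension $D_n=\binom{n+d}{d}$ and basis $q_1,\dots,q_{D_n}$. A \emph{Fekete set} of degree $n$ is a set $X_n=\{\xi_1,\dots,\xi_{D_n}\}\subset K$ that maximizes
\begin{equation}\label{eq:vdm}
 \bigl|\det\bigl(q_i(\xi_j)\bigr)_{i,j=1}^{D_n}\bigr|.
\end{equation}
Its elements, which we call nodes, are a classical choice for polynomial interpolation. On an interval they are the Gauss--Lobatto points, which are locally equally spaced as $n\to\infty$. For $d\ge2$ the determinant is no longer a product of pair interactions, and explicit solutions are known only in low degree, see \cite{Bos}. (The tensor product solution of \cite{BTW} concerns a different space of polynomials.)

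The macroscopic behavior is understood. Berman, Boucksom and Witt Nystr\"om \cite{BBW} proved that Fekete sets are equidistributed with respect to the pluripotential equilibrium measure. For convex bodies this measure was computed in \cite{BT,BLMR}. At the microscopic scale, separation estimates and Beurling--Landau densities have been obtained in several settings \cite{BLW,MO,AO,LO}. These results control how many nodes lie in a region, but they do not describe the pattern that the nodes form. This leaves the crystallization problem, in the sense of the survey \cite{BL}, for the energy defined by \eqref{eq:vdm}.

\begin{problem}\label{prob}
Let $d\ge2$. Do the Fekete points of $K$, magnified by the factor $n$ around an interior point, arrange themselves in a lattice as $n\to\infty$? If so, in which lattice?
\end{problem}

For the logarithmic pair energy in the plane, the optimality of the triangular lattice has recently been announced in \cite{OAI}, and rigidity is studied in \cite{MS}. Those works do not apply to \eqref{eq:vdm}, and we have not found an answer to Problem~\ref{prob} in the literature for any $K$.

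We show that the answer depends on $K$ and on the point, through a tiling property. It is affirmative for some sets in every dimension, and it is negative for the ball and the simplex.

\subsection{Notation and statement of main results}

Throughout, $d\ge2$ and $X_n$ is an arbitrary Fekete set of degree $n$. We consider two classes of sets. In each we define an open set $K^\circ\subset K$ and a symmetric convex body $\Sigma(x)$ for $x\in K^\circ$.

\medskip\noindent\emph{Convex bodies.}
Here $K^\circ=\inte K$. Following the inscribed ellipse method of Sarantopoulos \cite{Sar}, put
\begin{equation}\label{eq:h}
 h_x(y)=\inf\{t>0 : \exists a\in\R^d\ \forall s\in\R,\ \ x-a+a\cos s+t^{-1}y\sin s\in K\}.
\end{equation}
By \cite[Section 3]{BLMR}, $h_x$ is a norm, the Baran norm, and $h_x(y)$ is continuous in $(x,y)\in K^\circ\times\R^d$. We let $\Sigma(x)$ be the convex body with support function $h_x$. If $K=-K$ and $K^*$ is the polar body, then by the same reference
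\begin{equation}\label{eq:hsym}
 h_x(y)=\max_{p\in K^*}\frac{|\ip py|}{\sqrt{1-\ip px^2}}.
\end{equation}
In particular $\Sigma(0)=K^*$.

\medskip\noindent\emph{Chebyshev regions.}
Let $V=\{\theta\in\R^{d+1}:\sum\theta_j=0\}$, let $A_d=\Z^{d+1}\cap V$, and let $A_d^*$ be the orthogonal projection of $\Z^{d+1}$ onto $V$. Let $\Phi=(\Phi_1,\dots,\Phi_d)$, where $\Phi_k(\theta)$ is the $k$th elementary symmetric function of $e^{i\theta_1},\dots,e^{i\theta_{d+1}}$. Since $\overline{\Phi_k}=\Phi_{d+1-k}$, the map $\Phi$ takes values in a real form of $\C^d$, which we identify with $\R^d$. The Chebyshev region is $K_d=\Phi(V)$. For $d=2$ it is the region bounded by the deltoid. See \cite{LSX,LX} for interpolation and cubature on these regions.

The map $\Phi$ is a real analytic diffeomorphism of the alcove
\[ \Delta=\{\theta\in V:\theta_1>\dots>\theta_{d+1}>\theta_1-2\pi\} \]
onto an open set $K^\circ$. We put
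\begin{equation}\label{eq:Omega}
 \Omega=\{w\in V:\max_j w_j-\min_j w_j\le1\},\qquad
 \Sigma(\Phi(\theta))=\bigl(\Phi'(\theta)^{\mathsf T}\bigr)^{-1}\Omega .
\end{equation}
The body $\Omega$ is the Voronoi cell of $A_d$, and also the projection of $[0,1]^{d+1}$ onto $V$.

\medskip
A \emph{parallelohedron} is a convex body that tiles $\R^d$ by translations. We use the following facts, see \cite{McM}. A parallelohedron $\Sigma=-\Sigma$ is a polytope, and each facet satisfies $F=-F+\tau_F$ for a \emph{facet vector} $\tau_F$. The facet vectors generate a lattice $T$, and $\Sigma+T$ is a tiling. The projection of $\Sigma$ along any $(d-2)$-dimensional face is a parallelogram or a centrally symmetric hexagon. If it is always a hexagon, we say that $\Sigma$ \emph{has hexagonal belts}. In the plane this means that $\Sigma$ is a hexagon.

For a lattice $T$ we write $T^\sharp=\{z:\ip\tau z\in2\pi\Z\text{ for all }\tau\in T\}$. When $\Sigma(x)$ is a parallelohedron with lattice $T(x)$, we put
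\[ \Gamma(x)=T(x)^\sharp,\qquad \rho(x)=(2\pi)^{-d}|\Sigma(x)|, \]
so that $\rho(x)$ is the density of $\Gamma(x)$.

Two sets are \emph{$\varepsilon$-close} if every point of either set with norm at most $1/\varepsilon$ lies at distance less than $\varepsilon$ from the other set. Sets converge if, for every $\varepsilon>0$, they are eventually $\varepsilon$-close to the limit. A node $\xi\in X_n$ is \emph{$(\varepsilon,\Gamma)$-regular} if $n(X_n-\xi)$ is $\varepsilon$-close to $\Gamma$. A \emph{local limit at $x$} is a discrete set that is the limit of $n(X_n-x_n)$, where $x_n\to x$. Here and below, $n$ may run through any sequence tending to infinity.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $K$ be a convex body or a Chebyshev region, and let $x\in K^\circ$. Suppose that $\Sigma(x)$ is a parallelohedron with hexagonal belts. Let $C_n$ be axis-parallel cubes with centers $x_n\to x$ and sides $R_n/n\to0$, where $R_n\to\infty$. Then
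\[ \#(X_n\cap C_n)=(\rho(x)+o(1))R_n^d, \]
and for every $\varepsilon>0$ all but $o(R_n^d)$ of the nodes in $C_n$ are $(\varepsilon,\Gamma(x))$-regular.
\end{theorem}

The sequence $R_n$ may grow arbitrarily slowly. Since $\Sigma(0)=K^*$ for symmetric bodies, every parallelohedron with hexagonal belts occurs in the theorem. The Voronoi cell of a generic lattice is of this kind, so a generic lattice is the Fekete crystal at the center of some polytope. For example, one finds the body-centered cubic lattice at the center of the cuboctahedron, and $2\pi E_8$ at the center of the convex hull of the $240$ roots of $E_8$.

In the next two results the crystal occupies a macroscopic region.

\begin{theorem}\label{thm:cheb}
Let $K=K_d$ and $\varepsilon>0$. All but $o(D_n)$ of the nodes $\xi\in X_n$ lie in $K^\circ$ and are $(\varepsilon,\Gamma(\xi))$-regular, where
\[ \Gamma(\Phi(\theta))=\Phi'(\theta)(2\pi A_d^*). \]
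\end{theorem}

Fekete sets are affinely covariant. We will see that every centrally symmetric hexagon is an affine image of one of the form
\begin{equation}\label{eq:hex}
 K=\{x\in\R^2:|\ip{e_j}x|\le1,\ j=1,2,3\},\qquad |e_j|=1,\quad \sum_j c_je_j=0,\quad c_j>0.
\end{equation}
Let $\alpha_1,\alpha_2,\alpha_3$ be the angles of the triangle with side vectors $c_je_j$.

\begin{theorem}\label{thm:hex}
Let $K$ be the hexagon \eqref{eq:hex}. For $|x|<1$ put $v_j(x)=e_j/\sqrt{1-\ip{e_j}x^2}$. Then
\[ \Gamma(x)=\{z:\ip{v_1(x)}z\equiv\ip{v_2(x)}z\equiv\ip{v_3(x)}z \bmod 2\pi\}. \]
For every $\varepsilon>0$, all but $o(D_n)$ of the nodes $\xi$ in any compact subset of the open unit disc are $(\varepsilon,\Gamma(\xi))$-regular. The number of such regular nodes in the open unit disc is at least
\[ \Bigl(1-\frac{\alpha_1^2+\alpha_2^2+\alpha_3^2}{\pi^2}-o(1)\Bigr)D_n. \]
\end{theorem}

For the regular hexagon this proportion is $2/3$, and near the center the nodes form an equilateral triangular lattice with spacing $4\pi/(3n)$.

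Our last result shows that a tiling condition is necessary.

\begin{theorem}\label{thm:conv}
Let $K$ be a convex body or a Chebyshev region, and let $x\in K^\circ$.
\begin{enumerate}
\item[(a)] If some local limit at $x$ is a union of $m$ distinct translates of a lattice $\Gamma'$, then the translates of $\Sigma(x)$ by $(\Gamma')^\sharp$ cover almost every point exactly $m$ times. In particular, if some local limit is a translate of a lattice, then $\Sigma(x)$ is a parallelohedron.
\item[(b)] If $K$ is a ball or a simplex, then no local limit at any interior point is a finite union of translates of a lattice.
\end{enumerate}
\end{theorem}

Thus convergence to a lattice is decided at every interior point, except where $\Sigma(x)$ is a parallelohedron with a belt of four facets. We leave that case open. Theorem~\ref{thm:main} also does not exclude a vanishing proportion of defects.

\subsection{Outline of the proof}

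Fix $x\in K^\circ$, write $\Sigma=\Sigma(x)$, and let $h$ be its support function. We use $\widehat f(w)=\int f(z)e^{-i\ip wz}dz$, and we put
\[ \omega(z)=\prod_{j=1}^d\Bigl(\frac{\sin z_j}{z_j}\Bigr)^{2d+1},\qquad
   k(z)=\frac1{|\Sigma|}\int_\Sigma e^{i\ip wz}\,dw . \]
On $\R^d$ both functions are real and bounded by $1$ in absolute value, and $|\omega(z)|\le\|z\|_\infty^{-2d-1}$.

The first step is to pass the extremal property of $X_n$ to the limit.

\begin{proposition}\label{prop1}
There are a neighborhood $U$ of $x$ and constants $s,c_0>0$ with the following properties. The set $X_n\cap U$ is $s/n$-separated. The Fourier transform of $\omega(c_0\,\cdot)$ is supported in $\Sigma$. Every local limit $\Lambda$ at $x$ carries entire functions $(L_\lambda)_{\lambda\in\Lambda}$, real on $\R^d$, such that:
\begin{enumerate}
\item[(a)] $L_\lambda(\lambda')=\delta_{\lambda\lambda'}$ for $\lambda'\in\Lambda$, and $|L_\lambda(u+iv)|\le e^{h(v)}$ for $u,v\in\R^d$;
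\item[(b)] $|\det(L_{\lambda_i}(z_j))_{i,j=1}^m|\le1$ for all $m$, all $\lambda_i\in\Lambda$ and all $z_j\in\R^d$;
\item[(c)] if $0<\delta<1$, $w\in(1-\delta)\inte\Sigma$, $a\in\R^d$ and $f(z)=e^{i\ip wz}\omega(c_0\delta(z-a))$, then
\[ f(z)=\sum_{\lambda\in\Lambda}f(\lambda)L_\lambda(z),\qquad z\in\R^d. \]
\end{enumerate}
\end{proposition}

Behind this is the principle that polynomials of degree $n$ look locally like band-limited functions, which is studied by Huang \cite{Huang} in connection with sampling and packing. We prove the version that we need in Section~\ref{sec:prop1}.

The main step is to show that the differences of nodes concentrate on the zero set of $k$. Write $Q_R=[-R/2,R/2]^d$.

\begin{proposition}\label{prop2}
Suppose that $\Sigma$ is a parallelohedron. Let $\Lambda_j$ be local limits at $x$, let $R_j\to\infty$, and put $Z_j=\Lambda_j\cap Q_{R_j}$. Then
\begin{enumerate}
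\item[(a)] $\#Z_j=(\rho(x)+o(1))R_j^d$;
\item[(b)] for every $r>0$,
\[ \sum_{\substack{\lambda,\lambda'\in Z_j\\0<|\lambda-\lambda'|\le r}}|k(\lambda-\lambda')|=o(R_j^d). \]
\end{enumerate}
\end{proposition}

Part (a) is a density result of Landau type \cite{Landau}. The device of multiplying the Lagrange functions by a localizing factor is taken from Marzo and Ortega-Cerd\`a \cite{MO}. For part (b) we use the bound on \emph{all} minors in Proposition~\ref{prop1}(b), together with the Cauchy--Binet formula, to compare the nodes in a cube with a slightly dilated lattice.

Part (b) says that the exponentials with frequencies in $Z_j$ are locally almost orthogonal on $\Sigma$. A link between orthogonality of polynomial kernels and Fuglede's problem \cite{Fuglede} appears in \cite{AMO}. As in the work of Lev and Matolcsi \cite{LM}, orthogonality makes the diffraction measure a weak tiling. The last ingredient determines enough of that measure.

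\begin{proposition}\label{prop3}
Let $\Sigma=-\Sigma$ be a parallelohedron with hexagonal belts. Let $\gamma$ be a locally finite measure with $\gamma\ge\delta_0$ and $\mathbf 1_\Sigma*\gamma=1$ almost everywhere. Then $\gamma=\delta_0$ on $\inte(2\Sigma)$, and $\gamma(\{\tau_F\})=1$ for every facet $F$.
\end{proposition}

This is a counterpart of the uniqueness theorems for spectra of Greenfeld and Lev \cite{GL} in dimensions two and three. Propositions~\ref{prop2} and~\ref{prop3} are proved in Sections~\ref{sec:prop2} and~\ref{sec:prop3}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and the other theorems in Section~\ref{sec:rest}.

\section{Proof of Proposition \ref{prop1}}\label{sec:prop1}

\subsection{A lemma}

Polynomials may have complex coefficients in this section.

\begin{lemma}\label{lem:model}
Let $x_n\to x$.
\begin{enumerate}
\item[(a)] If $P_n\in\Pi_n$ and $|P_n|\le1$ on $K$, then the functions $P_n(x_n+z/n)$ form a normal family on $\C^d$. Every limit $f$ satisfies $|f(u+iv)|\le e^{h(v)}$.
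\item[(b)] If $0<t<1$ and $w\in\inte\Sigma$, then there are polynomials $P_n$ of degree at most $tn+O(1)$, uniformly bounded on $K$, with $P_n(x_n+z/n)\to e^{it\ip wz}$ locally uniformly on $\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof for convex bodies]
(a) For large $n$, the set $K$ contains a cube of fixed size centered at $x_n$. The Bernstein--Walsh inequality in each variable gives $|P_n(x_n+z/n)|\le e^{C|z|}$, which proves normality.

Let $u,v\in\R^d$ and $t>h(v)$. By the continuity of \eqref{eq:h} and convexity, for large $n$ there is an ellipse
\[ E_n(s)=x_n+u/n-a_n+a_n\cos s+t^{-1}v\sin s \]
contained in $K$. The vectors $a_n$ are bounded. The function $P_n\circ E_n$ is a trigonometric polynomial of degree at most $n$, bounded by $1$ on $\R$. Hence $|P_n(E_n(it/n))|\le e^t$. Since $E_n(it/n)=x_n+(u+iv)/n+O(n^{-2})$, we obtain $|f(u+iv)|\le e^t$.

(b) Let $C=(K-x)^*$, a convex body with $0$ in its interior. Let $W$ be the set of finite sums $\sum\nu_jc_jp_j$ with
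\begin{equation}\label{eq:W}
 p_j\in C,\quad c_j\in\R,\quad \nu_j>0,\quad \sum\nu_j=1,\quad \sum\nu_jp_j=0,\quad \sum\nu_jc_j^2\le1 .
\end{equation}
This set is convex, and its support function is
\[ g(y)=\sup\Bigl(\sum\nu_j\ip{p_j}y^2\Bigr)^{1/2}, \]
the supremum being over the $\nu_j,p_j$ in \eqref{eq:W}.

Suppose $g(y)\le1$. Then the concave envelope of $p\mapsto\ip py^2$ on $C$ is at most $1$ at $p=0$. Taking a supporting affine function there, we find $a\in\R^d$ with
\[ \ip py^2\le1+2\ip pa,\qquad p\in C . \]
Thus $(\ip pa^2+\ip py^2)^{1/2}\le1+\ip pa$, and so $\ip p{-a+a\cos s+y\sin s}\le1$ for all $p\in C$ and all $s$. By the bipolar theorem the corresponding ellipse lies in $K$, so $h(y)\le1$. Therefore $h\le g$, and $\inte\Sigma\subset W$.

Write $w=\sum_{j=1}^m\nu_jc_jp_j$ as in \eqref{eq:W}. The affine functions $u_j(x')=\nu_j(1-\ip{p_j}{x'-x})$ are non-negative on $K$ and have sum $1$. So $Y=(\sqrt{u_1},\dots,\sqrt{u_m})$ maps $K$ into the unit sphere of $\R^m$, and it is smooth near $x$.

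Let $Y_n=Y(x_n)$ and $b=(-\sqrt{\nu_j}\,c_j)_{j=1}^m$, and let $b_n$ be the projection of $b$ onto $Y_n^\perp$. For large $n$ define
\[ H_n(y)=\ip{Y_n+ib_n}y^{\lfloor2tn\rfloor}\prod_{j=1}^m\frac{1+y_j/Y_{n,j}}2,
 \qquad P_n(x')=\sum_\sigma H_n(\sigma Y(x')). \]
Here the pairing is bilinear, and $\sigma$ runs over the sign changes of the $m$ coordinates. The sum is even in each $y_j$, so it is a polynomial in the $u_j$ of degree at most $tn+m/2$. Since $|b_n|\le1$ and $b_n\perp Y_n$, we have $|\ip{Y_n+ib_n}y|\le1$ on the unit sphere. Hence the $P_n$ are uniformly bounded on $K$.

At $x'=x_n+z/n$ the terms with $\sigma\ne\mathrm{id}$ are $O(1/n)$, because of the product. The derivative $Y'(x_n)z$ is orthogonal to $Y_n$, so the remaining term tends to $\exp(2it\ip b{Y'(x)z})$. Finally, $2\ip b{Y'(x)z}=\sum\nu_jc_j\ip{p_j}z=\ip wz$.
\end{proof}

\begin{proof}[Proof for Chebyshev regions]
A symmetric polynomial in $d+1$ variables has degree at most $n$ in each variable if and only if it has total degree at most $n$ in the elementary symmetric functions. Hence $P\mapsto P\circ\Phi$ maps $\Pi_n$ onto the permutation invariant trigonometric polynomials with frequencies in $A_d^*\cap n\Omega$.

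Write $x=\Phi(\theta^0)$, $x_n=\Phi(\theta^n)$ and $J=\Phi'(\theta^0)$, with $\theta^0,\theta^n\in\Delta$. Locally uniformly in $z\in\C^d$,
\begin{equation}\label{eq:chart}
 x_n+z/n=\Phi\bigl(\theta^n+J^{-1}z/n+o(1/n)\bigr).
\end{equation}
A trigonometric polynomial with frequencies in $n\Omega$ that is bounded by $1$ on $V$ is bounded by $e^{nh_\Omega(\theta')}$ at $\theta+i\theta'$, where $h_\Omega$ is the support function of $\Omega$. Since $h(v)=h_\Omega(J^{-1}v)$, part (a) follows.

For (b), choose $m_n\in A_d^*$ with $m_n-tnJ^{\mathsf T}w$ bounded. The numbers $e^{i\theta^0_j}$ are distinct, so
\[ q(\theta)=\prod_{j\ne l}\frac{e^{i\theta_j}-e^{i\theta^0_l}}{e^{i\theta^0_j}-e^{i\theta^0_l}} \]
equals $1$ at $\theta^0$ and vanishes at $\sigma\theta^0$ for every permutation $\sigma\neq\mathrm{id}$. By \eqref{eq:chart}, the polynomials defined by
\[ P_n(\Phi(\theta))=\sum_\sigma q(\sigma\theta)e^{i\ip{m_n}{\sigma\theta-\theta^n}} \]
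have the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{prop1}}

\begin{proof}
Let $\ell_\xi$, $\xi\in X_n$, be the Lagrange basis of $\Pi_n$. If distinct nodes $\xi_1,\dots,\xi_m$ are replaced by $y_1,\dots,y_m\in K$, then \eqref{eq:vdm} is multiplied by $|\det(\ell_{\xi_i}(y_j))|$. By maximality,
\begin{equation}\label{eq:minor}
 \bigl|\det\bigl(\ell_{\xi_i}(y_j)\bigr)_{i,j=1}^m\bigr|\le1 .
\end{equation}
In particular $|\ell_\xi|\le1$ on $K$. Bernstein's inequality on a cube in $K$ gives $|\nabla\ell_\xi|\le Cn$ on a ball $U$ around $x$. As $\ell_\xi(\xi')=\delta_{\xi\xi'}$, the separation follows.

Let $n(X_n-x_n)\to\Lambda$. For each $\lambda\in\Lambda$ choose nodes $\xi_n(\lambda)$ with $n(\xi_n(\lambda)-x_n)\to\lambda$. By Lemma~\ref{lem:model}(a) and a diagonal argument, we may assume that $\ell_{\xi_n(\lambda)}(x_n+z/n)\to L_\lambda(z)$ for every $\lambda$. This gives (a), and \eqref{eq:minor} gives (b).

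Let $M$ be the diameter of $K$. Take $c_0\le(4d(2d+1)M)^{-1}$ so small that the support condition holds, and put $c=c_0\delta$. For odd $m$, the function
\[ p_m(t)=\frac{\sin(m\arcsin t)}{mt} \]
is a polynomial of degree $m-1$, and $|p_m(t)|\le\min(1,1/|mt|)$ on $[-1,1]$. Choose odd $m=m(n)$ with $m/n\to cM$, and put
\[ S_n(x')=\prod_{j=1}^d p_m\Bigl(\frac{x'_j-x_{n,j}-a_j/n}M\Bigr)^{2d+1}. \]
For large $n$ we have $\deg S_n\le\delta n/2$ and
\[ |S_n(x')|\le C(1+n|x'-x_n|)^{-2d-1},\qquad x'\in K. \]
Moreover $S_n(x_n+z/n)\to\omega(c(z-a))$ locally uniformly.

Apply Lemma~\ref{lem:model}(b) with $t=1-\delta$ and the frequency $w/t$. For large $n$ we have $P_nS_n\in\Pi_n$, so
\[ (P_nS_n)(x_n+z/n)=\sum_{\xi\in X_n}(P_nS_n)(\xi)\,\ell_\xi(x_n+z/n). \]
The nodes outside $U$ contribute $O(D_nn^{-2d-1})=o(1)$. By separation, the nodes in $U$ with $n|\xi-x_n|>R$ contribute $O(R^{-d-1})$, uniformly in $n$. Letting $n\to\infty$ and then $R\to\infty$ proves (c).
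\end{proof}

\section{Proof of Proposition \ref{prop2}}\label{sec:prop2}

We drop the index $j$ and write $Q=Q_R$, $Z=\Lambda\cap Q$, $N=\#Z$, $\Gamma=\Gamma(x)$ and $\rho=\rho(x)$. Fix $0<\delta<1/4$ and put $c=c_0\delta$. The terms $o(\cdot)$ refer to $R\to\infty$ with $\delta$ fixed. They are uniform in $\Lambda$, since all local limits are $s$-separated.

Since $\Sigma$ is a fundamental domain of $T$, the exponentials with frequencies in $\Gamma$ form an orthogonal basis of $L^2(\Sigma)$. Hence
\begin{equation}\label{eq:onb}
 k(y-y')=\delta_{yy'}\quad(y,y'\in\Gamma),\qquad
 \sum_{y\in\Gamma}k(z-y)k(z'-y)=k(z-z').
\end{equation}

\subsection{Proof of Proposition \ref{prop2} (a)}

\begin{proof}
We begin with the upper bound. By Proposition~\ref{prop1}(a) and the Paley--Wiener--Schwartz theorem, the function
\begin{equation}\label{eq:g}
 g_\lambda(z)=L_\lambda(z)\,\omega(c(z-\lambda))
\end{equation}
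has Fourier transform supported in $(1+\delta)\Sigma$. Also $|g_\lambda(z)|\le|\omega(c(z-\lambda))|$ on $\R^d$.

Let $\Gamma^+=(1+2\delta)^{-1}\Gamma$. Choose a Schwartz function $\varphi$ whose Fourier transform equals $\covol(\Gamma^+)$ on $(1+\delta)\Sigma$ and is supported in the interior of $(1+2\delta)\Sigma$. Poisson summation gives
\[ \delta_{\lambda\lambda'}=g_\lambda(\lambda')=\sum_{y\in\Gamma^+}g_\lambda(y)\varphi(\lambda'-y),\qquad\lambda,\lambda'\in Z. \]
The terms with $y\notin Q_{R+2b}$ form an $N\times N$ matrix whose absolute row sums are at most $C_\delta b^{-d-1}$. Fix $b$ so that this is less than $1$. Then the remaining terms form an invertible matrix, whose rank is at most $\#(\Gamma^+\cap Q_{R+2b})$. Thus
\begin{equation}\label{eq:upper}
 N\le\bigl((1+2\delta)^d\rho+o(1)\bigr)R^d .
\end{equation}

For the lower bound, let $\alpha=1-\delta$ and $Y=\alpha^{-1}\Gamma\cap\alpha Q$. Then
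\[ M:=\#Y=(\alpha^{2d}\rho+o(1))R^d. \]
For $y\in Y$ put
\[ f_y(z)=k(\alpha(z-y))\,\omega(c(z-y)). \]
The first factor is the average of $e^{i\ip w{z-y}}$ over $w\in\alpha\Sigma$. We may therefore average the absolutely convergent formula of Proposition~\ref{prop1}(c). Together with \eqref{eq:onb}, this gives
\[ \delta_{yy'}=f_y(y')=\sum_{\lambda\in\Lambda}f_y(\lambda)L_\lambda(y'),\qquad y,y'\in Y. \]
If $\lambda\notin Q$, then $\|\lambda-y\|_\infty\ge\delta R/2$. These terms contribute at most $C_\delta R^{-d-1}$ in total. Consider the real matrices
\[ A=(f_y(\lambda))_{y\in Y,\,\lambda\in Z},\qquad B=(L_\lambda(y))_{\lambda\in Z,\,y\in Y}. \]
We have shown that $\|AB-I_M\|\le C_\delta MR^{-d-1}=O(1/R)$. Consequently
\begin{equation}\label{eq:detAB}
 |\det AB|\ge(1-O(1/R))^M=e^{-o(R^d)} .
\end{equation}
In particular $M\le N$. Since $\delta$ is arbitrary, this and \eqref{eq:upper} prove (a).
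\end{proof}

\subsection{Proof of Proposition \ref{prop2} (b)}

\begin{proof}
By Proposition~\ref{prop1}(b), every $M\times M$ minor of $B$ has absolute value at most $1$. Write $A_S$ for the submatrix of $A$ with columns in $S\subset Z$. The Cauchy--Binet formula, used twice, and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CB}
 |\det AB|\le\sum_{\#S=M}|\det A_S|\le\binom NM^{1/2}\det(AA^{\mathsf T})^{1/2}.
\end{equation}
By part (a), $M/N\to\alpha^{2d}$. Let $H(t)=-t\log t-(1-t)\log(1-t)$, so that $\binom NM\le e^{NH(M/N)}$. From \eqref{eq:detAB} and \eqref{eq:CB}, the eigenvalues $s_1,\dots,s_M$ of $AA^{\mathsf T}$ satisfy
\[ \sum_i\log s_i\ge-(H(\alpha^{2d})+o(1))N . \]
On the other hand, \eqref{eq:onb} gives
\[ \sum_is_i=\sum_{\lambda\in Z}\sum_{y\in Y}f_y(\lambda)^2\le N . \]
Put $\beta=1-\alpha^{2d}+H(\alpha^{2d})$, which tends to $0$ with $\delta$. Since $(\sqrt t-1)^2\le t-1-\log t$ for $t>0$, the last two inequalities yield
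\[ \sum_i(\sqrt{s_i}-1)^2\le(\beta+o(1))N. \]
Also $\sum(\sqrt{s_i}+1)^2\le4N$, so $\sum|s_i-1|\le(2\sqrt\beta+o(1))N$. The matrix $G=A^{\mathsf T}A$ has the eigenvalues $s_i$ and $N-M$ further zeros. In trace norm, therefore,
\[ \|G-I_N\|_1\le(\beta+2\sqrt\beta+o(1))N . \]

Let $\Theta$ be the matrix with entries $\operatorname{sign}G_{\lambda\lambda'}$ for $0<|\lambda-\lambda'|\le r$, and $0$ elsewhere. By separation, $\|\Theta\|\le C_r$, with a constant independent of $\delta$. Hence
\begin{equation}\label{eq:offdiag}
 \sum_{0<|\lambda-\lambda'|\le r}|G_{\lambda\lambda'}|
 =\operatorname{tr}\bigl(\Theta(G-I_N)\bigr)\le C_r(\beta+2\sqrt\beta+o(1))N .
\end{equation}

It remains to compare $G$ with $k$. The series $\sum_{y\in\Gamma}k(z-y)^2=1$ converges locally uniformly by Dini's theorem. By periodicity,
\[ \sup_z\sum_{y\in\Gamma,\ |y-z|>b}k(z-y)^2\to0\qquad\text{as }b\to\infty. \]
It follows that
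\[ \kappa(\delta)^2:=\sup_z\sum_{y\in\Gamma}k(z-y)^2\bigl(1-\omega(c(z-y)/\alpha)\bigr)^2\to0\qquad\text{as }\delta\to0 . \]
Let $\lambda\in(1-2\delta)Q$. The column $(f_y(\lambda))_{y\in Y}$ of $A$, extended by zeros, is then within $\kappa(\delta)+o(1)$ of the unit vector $(k(\alpha(\lambda-y)))_y$ in $\ell^2(\alpha^{-1}\Gamma)$. It has norm at most $1$. By \eqref{eq:onb},
\[ |G_{\lambda\lambda'}-k(\alpha(\lambda-\lambda'))|\le2\kappa(\delta)+o(1),
 \qquad\lambda,\lambda'\in Z\cap(1-2\delta)Q . \]
At most $(C\delta+o(1))N$ points of $Z$ lie outside $(1-2\delta)Q$, and $k$ is Lipschitz. With \eqref{eq:offdiag} we conclude that
\[ \limsup_{R\to\infty}\frac1N\sum_{0<|\lambda-\lambda'|\le r}|k(\lambda-\lambda')|
 \le C_r'\bigl(\beta+\sqrt\beta+\kappa(\delta)+\delta\bigr). \]
Letting $\delta\to0$ proves (b).
\end{proof}

\section{Proof of Proposition \ref{prop3}}\label{sec:prop3}

\begin{proof}
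Put $\nu=\gamma-\delta_0\ge0$. Then $\mathbf 1_\Sigma*\nu=0$ almost everywhere on $\Sigma$, so $\int|\Sigma\cap(\Sigma+t)|\,d\nu(t)=0$. This means that $\nu(\inte 2\Sigma)=0$, which is the first assertion. For $\nu$-almost every $t$, the bodies $\Sigma$ and $\Sigma+t$ thus have disjoint interiors.

For $p\in\partial\Sigma$, let $C_t(p)$ be the tangent cone of $\Sigma+t$ at $p$. We take it to be empty if $p\notin\Sigma+t$. Since $\Sigma$ is a polytope, $\mathbf 1_{\Sigma+t}(p+u/j)\to\mathbf 1_{C_t(p)}(u)$ as $j\to\infty$, for all $t$ and $u$. By dominated convergence,
\begin{equation}\label{eq:cones}
 \nu\{t:u\in C_t(p)\}=1\qquad\text{for almost every }u\notin C_0(p).
\end{equation}

Let $E$ be a proper face of $\Sigma$, with Lebesgue measure of its own dimension (a point mass if $E$ is a vertex). A face of $\Sigma+t$ whose affine hull does not contain $E$ meets $E$ in a null set. By Fubini's theorem, almost every $p\in\relint E$ therefore has the following property: for $\nu$-almost every $t$ with $p\in\Sigma+t$, the affine hull of the smallest face of $\Sigma+t$ through $p$ contains $E$. We consider only such $p$.

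First let $E=F$ be a facet. The only possible non-empty cone is the outer half-space of $F$, and it occurs exactly when $p\in\relint(-F+t)$. So \eqref{eq:cones} gives
\begin{equation}\label{eq:facet}
 \nu\{t:p\in\relint(-F+t)\}=1\qquad\text{for almost every }p\in F .
\end{equation}

Next let $E$ be a $(d-2)$-dimensional face of $F$. The cones that occur are invariant under translations parallel to $E$, and we project them along $E$. The projection of $\Sigma$ is a centrally symmetric hexagon. Its three edge directions cut the plane into six sectors $S_1,\dots,S_6$, in cyclic order. The tangent cone at a vertex is a union of two consecutive sectors, and the tangent cone at an interior point of an edge is a union of three.

Number the sectors so that $C_0(p)=S_1\cup S_2$ and the outer half-plane of $F$ is $S_4\cup S_5\cup S_6$. The cones that do not overlap $C_0(p)$ have the index sets $34$, $45$, $56$, $345$ and $456$. Let $m_{34},\dots,m_{456}$ be the $\nu$-measures of the corresponding sets of $t$. Applying \eqref{eq:cones} in $S_3$ and in $S_4$, we find
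\[ m_{34}+m_{345}=1,\qquad m_{34}+m_{345}+m_{45}+m_{456}=1 . \]
Hence $m_{456}=0$. As $E$ was an arbitrary $(d-2)$-dimensional face of $F$,
\begin{equation}\label{eq:ridge}
 \nu\{t:p\in\relint(-F+t)\}=0
\end{equation}
for almost every $p$ in the relative boundary of $F$.

Suppose that $t\ne\tau_F$ and that $\relint(-F+t)$ meets $F$. Then $-F+t=F+(t-\tau_F)$ is a non-trivial translate of $F$ within its hyperplane. Its relative interior is connected and is not contained in $F$. It therefore meets the relative boundary of $F$ in a non-empty relatively open set, which has positive measure. By \eqref{eq:ridge} and Fubini's theorem, such $t$ form a $\nu$-null set. Now \eqref{eq:facet} reduces to $\nu(\{\tau_F\})=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The autocorrelation measure}

\begin{lemma}\label{lem:auto}
Suppose that $\Sigma$ has hexagonal belts. With the notation of Proposition~\ref{prop2} and $N_j=\#Z_j$,
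\[ \eta_j:=\frac1{N_j}\sum_{\lambda,\lambda'\in Z_j}\delta_{\lambda'-\lambda}
 \longrightarrow\sum_{y\in\Gamma}\delta_y\qquad\text{vaguely}. \]
\end{lemma}

\begin{proof}
By separation, every open ball of radius $s/2$ has $\eta_j$-measure at most $1$. It is therefore enough to identify a subsequential limit $\eta$. This limit is translation bounded, and its atoms have mass at most $1$. Proposition~\ref{prop2}(b) gives
\begin{equation}\label{eq:keta}
 k\,\eta=\delta_0 .
\end{equation}

Let $\psi\in C_c^\infty(\R^d)$ and $\widetilde\psi(z)=\overline{\psi(-z)}$. The function $\sum_{\lambda\in Z_j}\psi(\cdot-\lambda)$ has integral $N_j\int\psi$, and it is supported in a set of volume $(1+o(1))R_j^d$. The square of its $L^2$ norm is $N_j\int\psi*\widetilde\psi\,d\eta_j$. By the Cauchy--Schwarz inequality and Proposition~\ref{prop2}(a),
\[ \int\psi*\widetilde\psi\,d\eta\ge\rho\Bigl|\int\psi\Bigr|^2 . \]
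So $\eta-\rho\,dz$ is positive definite. By the Bochner--Schwartz theorem there is a tempered measure $\gamma\ge\delta_0$ such that
\begin{equation}\label{eq:gamma}
 \int\varphi\,d\eta=\rho\int\widehat\varphi\,d\gamma
\end{equation}
for all Schwartz functions $\varphi$.

Take $\varphi=k\psi$, whose Fourier transform is $|\Sigma|^{-1}\mathbf 1_\Sigma*\widehat\psi$. By \eqref{eq:keta} and the symmetry of $\Sigma$,
\[ \psi(0)=(2\pi)^{-d}\int\widehat\psi(w)\,(\mathbf 1_\Sigma*\gamma)(w)\,dw \]
for every Schwartz function $\psi$. Hence $\mathbf 1_\Sigma*\gamma=1$ almost everywhere, and Proposition~\ref{prop3} applies.

Choose a strictly positive Schwartz function $\varphi$ such that $\widehat\varphi\ge0$ is supported in $\inte(2\Sigma)$. For instance, let $\widehat\varphi$ be a Gaussian times $\chi*\chi$, where $\chi\ge0$ is a non-zero, smooth, even function supported in $\inte\Sigma$. By \eqref{eq:gamma} and Proposition~\ref{prop3}, every facet vector $\tau$ satisfies
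\[ \int\varphi\,d\eta=\rho\,\widehat\varphi(0),\qquad
   \int\varphi(z)\cos\ip\tau z\,d\eta(z)\ge\rho\,\widehat\varphi(0). \]
Since $\varphi>0$, we get $\cos\ip\tau z=1$ on the support of $\eta$. The facet vectors generate $T$, so $\eta$ is supported on $\Gamma$.

Finally, $T\cap\inte(2\Sigma)=\{0\}$, and Poisson summation gives
\[ \sum_{y\in\Gamma}\varphi(y)=\rho\,\widehat\varphi(0)=\sum_{y\in\Gamma}\eta(\{y\})\varphi(y). \]
As $\eta(\{y\})\le1$, all these masses equal $1$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\varepsilon>0$. We first show that $\Lambda_j-\lambda$ is $\varepsilon$-close to $\Gamma$ for all but $o(N_j)$ of the points $\lambda\in Z_j$. We may discard the $o(N_j)$ points within distance $1/\varepsilon$ of $\partial Q_{R_j}$.

By Lemma~\ref{lem:auto}, the compact set $\{z:|z|\le1/\varepsilon,\ \operatorname{dist}(z,\Gamma)\ge\varepsilon\}$ has $\eta_j$-measure $o(1)$. So only $o(N_j)$ of the sets $Z_j-\lambda$ meet it. For $y\in\Gamma$, the open ball around $y$ of radius $\min(\varepsilon,s/2)$ has $\eta_j$-measure $1-o(1)$, and it contains at most one point of each set $Z_j-\lambda$. So all but $o(N_j)$ of these sets meet it. Only finitely many $y$ are relevant, and the claim follows.

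The sequences $\Lambda_j$ and $R_j$ were arbitrary. Thus, given $\kappa>0$, the following holds for all large $R$ and every local limit $\Lambda$ at $x$. The number of points of $\Lambda\cap Q_R$ differs from $\rho R^d$ by at most $\kappa R^d$, and $\Lambda-\lambda$ is $(\varepsilon/2)$-close to $\Gamma$ for all but $\kappa R^d$ of them. Fix such an $R$, so large that an $s$-separated set has at most $\kappa R^d$ points within distance $1$ of $\partial Q_R$.

There are then a neighborhood $U'$ of $x$ and an integer $n_0$ with the following property. For $n\ge n_0$ and $x'\in U'$, the number of nodes in $x'+n^{-1}Q_R$ differs from $\rho R^d$ by at most $2\kappa R^d$, and all but $2\kappa R^d$ of them are $(\varepsilon,\Gamma)$-regular. Indeed, otherwise the property would fail along a sequence $n\to\infty$, $x'\to x$. By separation, a subsequence of $n(X_n-x')$ would converge to a local limit, contradicting the choice of $R$.

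For large $n$ we have $C_n\subset U\cap U'$. Divide $C_n$ into cubes of side $R/n$. The remainder, and the common faces of these cubes after an arbitrarily small shift of the grid, contain $O(RR_n^{d-1})$ nodes. Summing over the cubes and letting $\kappa\to0$ completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:cheb}, \ref{thm:hex} and \ref{thm:conv}}\label{sec:rest}

\subsection{A lemma}

\begin{lemma}\label{lem:macro}
Let $O\subset K^\circ$ be open. Suppose that for $x\in O$ the body $\Sigma(x)$ is a parallelohedron with hexagonal belts, and that $\Gamma(x)$ has a basis depending continuously on $x$. If $E\subset O$ is compact and $|\partial E|=0$, then
\[ \#(X_n\cap E)=n^d\int_E\rho(x)\,dx+o(n^d), \]
and all but $o(n^d)$ of the nodes $\xi\in E$ are $(\varepsilon,\Gamma(\xi))$-regular.
\end{lemma}

\begin{proof}
Cover $E$ by the cubes of a grid of mesh $n^{-1/2}$, with no node on their faces. Any sequence of these cubes has a subsequence that shrinks to a point $x\in E$. Theorem~\ref{thm:main} applies to it with $R_n=n^{1/2}$. By continuity, an $(\varepsilon/2,\Gamma(x))$-regular node $\xi$ close to $x$ is $(\varepsilon,\Gamma(\xi))$-regular. Hence both conclusions hold uniformly over the cubes, with errors $o(n^{d/2})$. Summing over the cubes proves the lemma.
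\end{proof}

\subsection{Proof of Theorem \ref{thm:cheb}}

\begin{proof}
The body $\Omega$ is a sum of $d+1$ segments, any $d$ of which have independent directions. A $(d-2)$-dimensional face is a translate of a sum of $d-2$ of them. The projection along it is a sum of three pairwise non-parallel segments, hence a hexagon. So $\Omega$ has hexagonal belts. Its lattice is $A_d$, and $A_d^\sharp=2\pi A_d^*$. With \eqref{eq:Omega} this gives the formula for $\Gamma$.

We have $|\Omega|=\sqrt{d+1}$ and $|\Delta|=(2\pi)^d\sqrt{d+1}/(d+1)!$. Therefore
\[ \int_{K^\circ}\rho(x)\,dx=\frac{|\Omega|\,|\Delta|}{(2\pi)^d}=\frac1{d!}=\lim_{n\to\infty}\frac{D_n}{n^d}. \]
The theorem follows from Lemma~\ref{lem:macro} by exhausting $K^\circ$ with compact sets.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hex}}

\begin{proof}
A hexagon centered at the origin is given by $|\ip{p_j}x|\le1$, $j=1,2,3$. After changing signs, $\sum c_jp_j=0$ with $c_j>0$. No inequality is redundant, which means that the $c_j$ satisfy the strict triangle inequalities. So there are unit vectors $e_j$ with $\sum c_je_j=0$, and a linear change of variables gives \eqref{eq:hex}.

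By \eqref{eq:hsym}, $h_x(y)\le1$ if and only if $\ip px^2+\ip py^2\le1$ on $K^*$. It is enough to test the vertices $\pm e_j$, and so
\[ \Sigma(x)=\conv\{\pm v_1,\pm v_2,\pm v_3\}. \]
Put $b_j=c_j\sqrt{1-\ip{e_j}x^2}$, so that $\sum b_jv_j=0$. The body $\Sigma(x)$ is a hexagon exactly when the $b_j$ satisfy the strict triangle inequalities, that is, when Heron's expression
\[ \mathcal H(x)=2\sum_{i<j}b_i^2b_j^2-\sum_jb_j^4 \]
is positive.

This expression is an even polynomial in $x$. Its quartic part is Heron's expression for the numbers $c_j\ip{e_j}x$, and it vanishes because these have sum zero. For $|x|=1$ we have $b_j=|c_j\ip{e_j}{x^\perp}|$, so $\mathcal H(x)=0$ for the same reason. Hence
\[ \mathcal H(x)=\mathcal H(0)(1-|x|^2), \]
and $\Sigma(x)$ is a hexagon for $|x|<1$. Its edges are $[v_i,-v_j]$, $i\ne j$, with facet vectors $v_i-v_j$. This gives $\Gamma(x)$, and Lemma~\ref{lem:macro} applies in the open unit disc.

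The area of $\Sigma(x)$ is $\sum_{i<j}|\det(v_i,v_j)|$. Each term is the absolute Jacobian of the map $x\mapsto(\theta_i,\theta_j)$, where $\theta_i=\arccos\ip{e_i}x$. The angle between $e_i$ and $e_j$ is $\phi=\pi-\alpha_l$, where $l$ is the third index. Lifting the disc to the upper unit hemisphere, we see that its image is the rectangle
\[ |\theta_i-\theta_j|<\phi<\theta_i+\theta_j<2\pi-\phi, \]
of area $2\alpha_l(\pi-\alpha_l)$. Since $\sum\alpha_l=\pi$,
\[ \int_{|x|<1}\rho(x)\,dx=\frac{\pi^2-\alpha_1^2-\alpha_2^2-\alpha_3^2}{2\pi^2}. \]
As $D_n\sim n^2/2$, the last assertion follows by exhausting the disc.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conv}}

\begin{proof}
(a) Write $\Lambda=\Gamma'+\mathcal A$ with $\#\mathcal A=m$, and let $T'=(\Gamma')^\sharp$. Fix $w\in\R^d$.

Suppose that $w+t_j\in\inte\Sigma$ for distinct $t_0,\dots,t_m\in T'$. There are coefficients $b_j$, not all zero, with $\sum_jb_je^{i\ip{t_j}a}=0$ for all $a\in\mathcal A$. The function
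\[ \omega(c_0\delta z)\sum_{j=0}^mb_je^{i\ip{w+t_j}z} \]
then vanishes on $\Lambda$. For small $\delta$, Proposition~\ref{prop1}(c) shows that it vanishes identically, which is false. So $w+T'$ has at most $m$ points in $\inte\Sigma$.

Conversely, let $a'\in\mathcal A$, and let $g_{a'}$ be as in \eqref{eq:g}. For $a\in\mathcal A$, Poisson summation gives
\[ \delta_{aa'}e^{-i\ip wa}=\sum_{y\in\Gamma'}g_{a'}(a+y)e^{-i\ip w{a+y}}
 =\frac1{\covol(\Gamma')}\sum_{t\in T'}\widehat{g_{a'}}(w+t)\,e^{i\ip ta}. \]
Thus the vectors $(e^{i\ip ta})_{a\in\mathcal A}$ with $t\in T'$ and $w+t\in(1+\delta)\Sigma$ span $\C^m$. Letting $\delta\to0$, we see that $w+T'$ has at least $m$ points in $\Sigma$. Since $|\partial\Sigma|=0$, part (a) follows.

(b) For the unit ball, \eqref{eq:hsym} gives
\[ h_x(y)^2=|y|^2+\frac{\ip xy^2}{1-|x|^2}. \]
For a simplex, use barycentric coordinates, with $\sum x_j=1$ and $\sum y_j=\sum a_j=0$. The ellipse in \eqref{eq:h} with $t=1$ lies in $K$ exactly when $y_j^2\le x_j^2-2a_jx_j$ for all $j$. Such an $a$ exists exactly when $\sum y_j^2/x_j\le1$. Hence $h_x(y)^2=\sum y_j^2/x_j$.

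In both cases $\Sigma(x)$ is an ellipsoid. The boundaries of two distinct translates of an ellipsoid meet inside a hyperplane. Since $d\ge2$, there is a point of $\partial\Sigma(x)$ that lies on the boundary of no other lattice translate. The covering multiplicity jumps by one across $\partial\Sigma(x)$ near that point, so it is not constant almost everywhere. Part (b) now follows from part (a).
\end{proof}

\end{document}
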